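\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PPAD}{\mathsf{PPAD}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\mR}{\mathbf{R}}
\newcommand{\mC}{\mathbf{C}}
\newcommand{\mA}{\mathbf{A}}
\newcommand{\mB}{\mathbf{B}}
\newcommand{\EOL}{\textsc{EndOfLine}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Tight Computational Lower Bounds for Regret Minimization\\ in Multi-Player Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
After $T$ iterations of no-regret learning, the average play in a game is an approximate \emph{coarse correlated equilibrium (CCE)} that is \emph{$T$-sparse}, meaning a mixture of $T$ product distributions. Multiplicative weights update reaches precision $\epsilon$ with $T=O(\log n/\epsilon^2)$, for $n$ actions per player and any number of players. We prove that this is optimal up to a constant factor, even for a centralized algorithm that knows the game. Namely, for an absolute constant $c>0$, computing a $(c\log n/\epsilon^2)$-sparse $\epsilon$-CCE of a succinctly represented game is $\PPAD$-hard. Under the PCP conjecture for $\PPAD$, the same holds in graphical games of bounded degree.

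We then turn to games given by explicit payoff tables of size $N$, where previous lower bounds required vanishing precision. For an absolute constant $\epsilon$, and under the exponential time hypothesis for $\PPAD$, we show that polynomial-time algorithms need i) sparsity $(\log N)^{\Omega(1)}$ in general and ii) sparsity $k^{\Omega(1)}$ with $k$ players. Finally, we show that multiplicative weights update is \emph{not} optimal for explicit tables: sparsity $O(\sqrt{\log N})$ is attainable in expected polynomial time.
\end{abstract}

\section{Introduction}

Players who minimize regret in a repeated game converge, on average, to the set of coarse correlated equilibria (CCE). The standard algorithm, \emph{multiplicative weights update (MWU)}, has regret $O(\sqrt{T\log n})$ after $T$ iterations with $n$ actions, and no algorithm does better against an adversary~\cite{CL06}. Learners who face one another can do better. With $k$ players, optimistic MWU has regret $O(k\log n\log^4T)$~\cite{DFG21}, and recent dynamics remove the dependence on $T$ altogether~\cite{LFO26,ALM26}. However, the guarantee of optimistic MWU deteriorates with the number of players, whereas that of MWU does not. It also retains the factor $\log n$. This raises a basic question: \emph{are the $O(\log n/\epsilon^2)$ iterations of MWU necessary to reach precision $\epsilon$ in games?}

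If the players know the game and can coordinate, the only possible obstacle is computational, since they could play a Nash equilibrium from the start. One therefore studies the complexity of computing a CCE that is a mixture of $T$ product distributions~\cite{FGK23}. Anagnostides, Kalavasis, and Sandholm~\cite{AKS24} brought this program to normal-form games. They proved sum-of-squares lower bounds for sparse correlated equilibria as evidence that existing learning algorithms are nearly optimal, and they conjectured $\PPAD$-hardness. Chen, Daskalakis, Farina, Golowich, and Platanos~\cite{CDFGP26} recently proved that, in three-player games, sparse CCE are $\PPAD$-hard for every constant $T$ at inverse-polynomial precision. Assuming that $\PPAD$ has no quasipolynomial algorithms, they extended this to $T=\exp((\log N)^a)$ and $\epsilon=\exp(-(\log N)^b)$, where $N$ is the size of the game and $a<b<1$.

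These hardness results have $\epsilon T\ll1$. They rule out regret far below one, and so remain distant from the guarantee of MWU. At constant precision the known results point the other way: in two-player games, sparsity $O(1/\epsilon)$ is attainable in polynomial time, whatever the number of actions~\cite{CDFGP26}.

Our main contribution is to answer the question above for multi-player games. When the game is given succinctly, the adversarial bound $\sqrt{T\log n}$ is also the computational limit of self-play. When it is given by its payoff tables, the number of iterations needed at constant precision is polylogarithmic in the size of the game, but polynomially smaller than that of MWU.

\subsection{Preliminaries}

\paragraph{Games and equilibria} A game has $k\geq2$ players, each with $n\geq2$ actions and a utility function $u_i:[n]^k\to[-1,1]$, extended multilinearly to mixed strategies. For a distribution $\mu$ on $[n]^k$, let
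\[
\gap_i(\mu):=\max_{a_i'\in[n]}\ \E_{a\sim\mu}\big[u_i(a_i',a_{-i})-u_i(a)\big].
\]

\begin{definition}
A distribution $\mu$ is an \emph{$\epsilon$-CCE} if $\gap_i(\mu)\leq\epsilon$ for every player $i$. It is \emph{$T$-sparse} if $\mu=\sum_{t=1}^T\alpha^{(t)}x^{(t)}$, where $\alpha$ is a probability vector and each \emph{component} $x^{(t)}=x^{(t)}_1\otimes\dots\otimes x^{(t)}_k$ is a product distribution. It is \emph{uniform} $T$-sparse if $\alpha^{(t)}=1/T$ for all $t$.
\end{definition}

An algorithm outputs a sparse distribution by listing the weights and the mixed strategies as rational numbers. If the players choose $x^{(1)},\dots,x^{(T)}$ and each has external regret at most $\epsilon T$, the average of the $x^{(t)}$ is a uniform $T$-sparse $\epsilon$-CCE. Our lower bounds allow arbitrary weights.

\paragraph{Representations} A \emph{circuit game} is given by a Boolean circuit that maps an action profile to the utilities. In a \emph{graphical game} of degree $D$, each utility depends on at most $D$ other players and is given by a table. An \emph{explicit game} lists all $N:=kn^k$ utilities.

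\paragraph{Complexity assumptions} \EOL{} is the canonical $\PPAD$-complete problem. Some of our results use one of two hypotheses from~\cite{BPR16}, which we state as in~\cite{Rub16}.
\begin{itemize}
\item \emph{ETH for $\PPAD$}: instances of \EOL{} of length $L$ require time $2^{\widetilde\Omega(L)}$.
\item \emph{PCP for $\PPAD$}: for some constants $\epsilon',\delta'>0$, it is $\PPAD$-hard to find, in a polymatrix game of degree three with two actions per player, a mixed profile in which all but a $\delta'$ fraction of the players are $\epsilon'$-best responding.
\end{itemize}
A proof of the second has been announced~\cite{OAI26}; we retain it as a hypothesis.

\subsection{Our results}

We begin with succinct games. Here MWU computes an $O(\log n/\epsilon^2)$-sparse $\epsilon$-CCE in polynomial time, using sampled feedback in circuit games and exact feedback in graphical games. Our main result is a matching lower bound.

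\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Let $n\geq2$ and $T\geq1$ be integers, and let
\[
\epsilon=c\cdot\min\Big\{1,\sqrt{\tfrac{\log n}{T}}\Big\}.
\]
An instance of \EOL{} of length $L$ reduces, in time $\poly(L,n,2^{\log^2(2T)})$, to computing a $T$-sparse $\epsilon$-CCE of a circuit game with $n$ actions per player. In particular, that problem is $\PPAD$-hard for every fixed $n$ and $T$, and it remains so for $n=\poly(L)$ and $T=2^{O(\sqrt{\log L})}$.
\end{theorem}

\begin{theorem}\label{thm:graphical}
Assume PCP for $\PPAD$. There is an absolute constant $c>0$ such that, for every fixed $n$ and $T$ and for $\epsilon$ as above, computing a $T$-sparse $\epsilon$-CCE is $\PPAD$-hard in graphical games with $n$ actions per player and degree $2^{O(\log^2(2T))}$.
\end{theorem}

Thus, for $\epsilon\leq c$, sparsity $\lfloor c^2\log n/\epsilon^2\rfloor$ is already hard. In terms of regret, no polynomial-time dynamics can guarantee $c\sqrt{T\log n}$ for $T\geq\log n$ and any number of players, unless $\PPAD$ is easy. Taking $n=2$ and $T=2^{\Theta(\sqrt{\log L})}$ also rules out regret polylogarithmic in all of $k$, $n$, and $T$. The lower bounds hold a fortiori for correlated equilibria, with respect to any set of deviations that contains the constant ones. For sets of size $\poly(n)$, such as the one used in~\cite{AKS24}, they match the $O(\log n/\epsilon^2)$ upper bound that follows from~\cite{GGM08}.

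We next turn to explicit games. At constant precision even Nash equilibria can be found in quasipolynomial time~\cite{LMM03}, so $\PPAD$-hardness is not to be expected.

\begin{theorem}\label{thm:explicit}
Assume ETH for $\PPAD$. There are absolute constants $\epsilon,c,C>0$ such that the following hold for explicit games.
\begin{enumerate}
\item No polynomial-time algorithm computes a $(\log N)^c$-sparse $\epsilon$-CCE of every game.
\item For every fixed $T$ and every fixed $k\geq(2T)^C$, computing a $T$-sparse $\epsilon$-CCE of a $k$-player game requires time $N^{(\log N)^{1-o(1)}}$.
\end{enumerate}
\end{theorem}

To our knowledge, this is the first hardness result at constant precision for explicit games and any sparsity $T\geq2$, without a welfare constraint. It shows that sparsity depending on $\epsilon$ alone, which is attainable with two players~\cite{CDFGP26}, is unattainable in general. The number of players grows with $T$, and we do not settle the three-player case.

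Our last result shows that Theorem~\ref{thm:main} cannot extend to explicit games with a fixed number of players.

\begin{theorem}\label{thm:upper}
Given an explicit game and $\epsilon\in(0,1)$, a randomized algorithm with expected running time $\poly(N,1/\epsilon)$ outputs a uniform $T$-sparse $\epsilon$-CCE with $T=O(\epsilon^{-7/2}\sqrt{\log N})$. If $n$ is large enough in terms of $k$ and $\epsilon$, then $T=O(\epsilon^{-3/2}\sqrt{\log n})$.
\end{theorem}

\subsection{Technical overview}

Earlier reductions repeat a hard game for $H=O(\log T)$ rounds with a public history. The index of the component carries at most $\log T$ bits, so in most rounds the history reveals everything relevant about it. The trouble is that a strategy must specify a solution for every history, and encoding this in normal form shrinks the payoffs to inverse-polynomial size. We keep the $\log T$ bits argument but dispense with the public history. Instead, the state of each round is an average over a large population. Conditioned on a component, the players are independent, so the whole sequence of states stays close to a deterministic \emph{reference trajectory}. The reduction computes the $T$ reference trajectories and finds a solution on one of them.

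\paragraph{Betting on a Brouwer displacement} For Theorem~\ref{thm:main}, let $F$ be the displacement of a hard Brouwer function. The game has $H$ layers. In layer $s$, each player bets on the sign of one coordinate of $F(z_s)$, and the point $z_s$ is the average bet multiplied by a large factor $\kappa$. Since $F$ points inward outside the unit cube, the players' average payoff is at most $1/\kappa$, \emph{however they are correlated}. It remains to show that a typical player has a fixed action that earns $\Omega(\sqrt{\log n/T})$.

\paragraph{Private labels and random signs} A player's \emph{label} records the signs of its own coordinate of $F$ in the earlier layers. By the $\log T$ bits argument, the label predicts the next sign in most layers. There are at most $T$ reference labels, but a player has only $\log n$ bits with which to respond to them. We therefore give each player a hash function that sends labels to about $\log n$ buckets with random signs, and an action selects one sign per bucket. The best action then earns the same $\sqrt{\log n/T}$ as in the adversarial lower bound. Knowing the hash functions does not help an algorithm: it can cancel these gains only by making $F$ small, which solves the Brouwer instance.

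\paragraph{Building the learner into the game} For Theorem~\ref{thm:explicit}, two populations play a hard bimatrix game for $H$ rounds. An action is a list of $T$ \emph{experts}, each a sequence of $H$ moves, and the game runs MWU over that list on the player's behalf. A deviating player lists, for each component, the best responses to its reference trajectory. It then does almost as well as if it knew the component. Perturbations grow by a factor $e^{O(H)}=\poly(T)$, so $\poly(T)$ players suffice.

\paragraph{Long steps} For Theorem~\ref{thm:upper}, we run an implicit version of MWU with step size $\eta\approx\sqrt{\log n}$. Each step is a fixed-point problem, and a random guess solves it approximately with probability $e^{-O(k\eta^2/\epsilon)}$.

\subsection{Related work}

The use of sparse equilibria to bound learning, and the argument that the component can be learned at a cost of $\log T$, are due to Foster, Golowich, and Kakade~\cite{FGK23}, who studied Markov games. They were developed for extensive-form games in~\cite{AKSZ24,PR24a}, and for normal-form games in~\cite{CDFGP26}. In~\cite{FGK23,PR24a} a deviating player aggregates over the components with an experts algorithm; in Section~\ref{sec:explicit} we make such an algorithm part of the game. Sparse CCE with near-optimal welfare were shown to be hard in~\cite{AKS24b}. For swap regret, $(\log n/\epsilon)^{O(1/\epsilon)}$ iterations suffice~\cite{DDFG24,PR24b}. Together with Theorem~\ref{thm:explicit}, this shows that the sparsity of correlated equilibria in explicit games is also $(\log N)^{\Theta(1)}$ at small constant precision.

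Encoding a Brouwer instance in a game with many players goes back to~\cite{Bab16}, and the case $T=1$ of Theorem~\ref{thm:main} follows from Rubinstein~\cite{Rub16}. Random signs on blocks of rounds are a standard device in adversarial lower bounds~\cite{CL06,BPS09}. Our hash functions are those of CountSketch~\cite{CCF04}, analyzed by the fourth moment method~\cite{Ber97}. Theorem~\ref{thm:upper} combines the implicit update of clairvoyant MWU~\cite{PSS22} with the sampling arguments of~\cite{LMM03,BBP14}. That equilibria of bounded density can be found by searching among few sampled actions was observed in~\cite{DGHS24}.

\section{Further preliminaries}

\paragraph{Notation} We write $\log$ for the base-two logarithm, $\Ent$ for Shannon entropy in bits, and $\Delta^m$ for the probability simplex in $\R^m$. For $v\in\R^m$, $\|v\|:=(\frac1m\sum_jv_j^2)^{1/2}$ is the \emph{normalized} Euclidean norm, while $\|v\|_1:=\sum_j|v_j|$ is not normalized. Note that $\frac1m\|v\|_1\leq\|v\|$. We let $\Pi$ be the coordinatewise projection onto $[0,1]^m$.

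\paragraph{Hard problems} We reduce from two problems studied by Rubinstein.

\begin{theorem}[{\cite[Theorem 3.2]{Rub16}}]\label{thm:brouwer}
There is a constant $\rho>0$ for which the following is $\PPAD$-hard. Given a circuit for a function $f:[0,1]^m\to[0,1]^m$ that is $(1/\rho)$-Lipschitz with respect to $\|\cdot\|$, find $y\in[0,1]^m$ with $\|f(y)-y\|\leq\rho$.
\end{theorem}

Decreasing $\rho$ if necessary, we take $1/\rho$ to be an integer. We access $f$ only by evaluating it at rational points to additive error $\delta$, in time polynomial in the input and $1/\delta$.

\begin{theorem}[{\cite[Theorem 1.2]{Rub16}}]\label{thm:bimatrix}
There is a constant $\epsilon_0>0$ such that, under ETH for $\PPAD$, finding an $\epsilon_0$-Nash equilibrium of an $m\times m$ bimatrix game with payoffs in $[0,1]$ requires time $m^{(\log m)^{1-o(1)}}$.
\end{theorem}

\paragraph{Multiplicative weights} Given reward vectors $g_1,g_2,\dots\in[0,1]^T$, MWU with step size $\eta$ plays in round $s$ the distribution $w_s\propto\exp(\eta\sum_{r<s}g_r)$.

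\begin{fact}[{\cite[Theorem 2.2]{CL06}}]\label{fact:mwu}
For every sequence of rewards and every $e\in[T]$,
\[
\sum_{s=1}^H\langle w_s,g_s\rangle\geq\sum_{s=1}^Hg_s(e)-\frac{\ln T}{\eta}-\frac{\eta H}{8}.
\]
\end{fact}

We also use that if $w\propto\exp(v)$ and $w'\propto\exp(v')$, then $\|w-w'\|_1\leq2\|v-v'\|_\infty$. This follows by differentiating along the segment from $v$ to $v'$.

\section{Hard games in succinct form}\label{sec:succinct}

In this section, we prove Theorems~\ref{thm:main} and~\ref{thm:graphical}. Fix $n$, $T$, and an instance $f$ of Theorem~\ref{thm:brouwer}.

\subsection{The construction}

\paragraph{Parameters} Let $\lambda:=1+1/\rho$ and $\gamma:=\rho^2/24$, and set
\[
\epsilon:=\frac\gamma4\min\Big\{1,\sqrt{\tfrac{\log n}{T}}\Big\},\qquad
H:=\Big\lceil\frac{\log(2T)}{\gamma}\Big\rceil,\qquad
\kappa:=\Big\lceil\frac{4\sqrt T}{\gamma}\Big\rceil,
\]
\[
\Lambda:=\frac{5\lambda\kappa H}{\gamma},\qquad
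M:=\kappa^2(1+\Lambda)^{2H+2},\qquad
\delta:=\frac1{mM}.
\]
Then $1/\kappa\leq\epsilon$ and $M=2^{O(\log^2(2T))}$. Let $d$ be the largest power of two that is at most $\min\{\log n,T\}$. Since $d\geq\frac12\min\{\log n,T\}$, we have $1+T/d\leq3\max\{1,T/\log n\}$, and hence
\begin{equation}\label{eq:signal}
\frac{3\gamma}{\sqrt{3(1+T/d)}}\geq4\epsilon.
\end{equation}

\paragraph{The displacement} Let $\hat f$ be the output of a fixed procedure that evaluates $f$ to error $\delta$ in each coordinate, with values in $[0,1]^m$. For rational $z\in\R^m$, let $F_j(z)$ be $\hat f_j(\Pi z)-z_j$ truncated to $[-1,1]$.

\begin{lemma}\label{lem:F}
For all $z$, $z'$, and $j$:
\begin{enumerate}
\item $z_jF_j(z)\leq1$;
\item $\|F(z)-F(z')\|\leq\lambda\|z-z'\|+2\delta$;
\item if $\frac1m\|F(z)\|_1\leq6\gamma$, then $y=\Pi z$ satisfies $\|f(y)-y\|\leq\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim is clear if $z_j\in[0,1]$; otherwise $F_j(z)$ and $z_j$ have opposite signs. The second holds because projection and truncation are nonexpansive. For the third, we have $|\hat f_j(y)-y_j|\leq|F_j(z)|$. Indeed, equality holds when $z_j\in[0,1]$, and moving $z_j$ out of that interval can only increase $|F_j|$. Hence $\|\hat f(y)-y\|^2\leq\frac1m\|F(z)\|_1\leq\rho^2/4$, and the claim follows from $\delta\leq\rho/2$.
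\end{proof}

\paragraph{Players and actions} Let $\mathcal H$ be a family of functions $\{0,1\}^H\to[d]$ whose values are uniform and pairwise independent. Let $\mathcal S$ be a family of functions $\{0,1\}^H\to\{\pm1\}$ whose values are uniform and $4$-wise independent. Truncating the values of polynomials of degree at most $1$ and $3$ over the field with $2^H$ elements gives such families, indexed by sets of sizes $2^{2H}$ and $2^{4H}$. Let $\Theta:=\{\gamma r/M:r\in[M]\}$.

There is one player for each tuple
\[
i=(s,j,\tau,h,\sigma)\in[H]\times[m]\times\Theta\times\mathcal H\times\mathcal S.
\]
We call $s$ its \emph{layer}. Whenever a player $i$ appears in a formula, $s,j,\tau,h,\sigma$ refer to its tuple. The players with given $s$ and $j$ form a group $G_{s,j}$ of size $K:=M2^{6H}$. An action is a function $a_i:[d]\to\{\pm1\}$. There are $2^d\leq n$ such functions, and we repeat some of them to obtain exactly $n$ actions.

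\paragraph{Utilities} An action profile determines points $z_1,\dots,z_H\in\R^m$ one layer at a time. The \emph{label} $\ell_i\in\{0,1\}^H$ of player $i$ has $r$th bit $\mathbf 1\{F_j(z_r)\geq\tau\}$ for $r<s$, and its other bits are $0$. We then define
\begin{equation}\label{eq:game}
b_i:=a_i(h(\ell_i))\,\sigma(\ell_i),\qquad
z_{s,j}:=\frac\kappa K\sum_{i\in G_{s,j}}b_i,\qquad
u_i(a):=b_iF_j(z_s).
\end{equation}
The game has $m\cdot2^{O(\log^2(2T))}$ players, and its circuit can be constructed within the time stated in Theorem~\ref{thm:main}. By Lemma~\ref{lem:F}, every action profile and every group satisfy
\begin{equation}\label{eq:welfare}
\frac1K\sum_{i\in G_{s,j}}u_i(a)=\frac{z_{s,j}F_j(z_s)}{\kappa}\leq\epsilon.
\end{equation}

\subsection{The reference trajectory}

Let $x$ be a product distribution, and let $\bar a_i:[d]\to[-1,1]$ be the mean action of player $i$. Running the recursion above with $\bar a_i$ in place of $a_i$ yields \emph{reference labels} $\bar\ell_i$ and \emph{reference points} $\bar z_s$. These can be computed exactly in polynomial time. The next lemma shows that they determine the value of deviations.

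\begin{lemma}\label{lem:stable}
For every product distribution $x$, the average over all players $i$ of
\[
\max_{a_i'}\Big|\,\E_{a\sim x}\,u_i(a_i',a_{-i})-a_i'(h(\bar\ell_i))\,\sigma(\bar\ell_i)\,F_j(\bar z_s)\Big|
\]
is at most $\epsilon$.
\end{lemma}

\begin{proof}
Draw $a\sim x$. Let $D_{s,j}:=|F_j(z_s)-F_j(\bar z_s)|$ and $e_s:=\E\|D_s\|$. Let $\pi_{s,j}$ be the fraction of players in $G_{s,j}$ with $\ell_i\neq\bar\ell_i$. The $r$th bits of $\ell_i$ and $\bar\ell_i$ differ only if $\tau$ lies in an interval of length $D_{r,j}$. That interval contains at most $MD_{r,j}/\gamma+1$ points of $\Theta$. Therefore $\pi_{s,j}\leq\frac1\gamma\sum_{r<s}D_{r,j}+\frac HM$, and so
\begin{equation}\label{eq:labels}
\E\|\pi_s\|\leq\frac1\gamma\sum_{r<s}e_r+\frac HM.
\end{equation}
Next, define
\[
\xi_{s,j}:=\frac\kappa K\sum_{i\in G_{s,j}}\big(a_i(h(\bar\ell_i))-\bar a_i(h(\bar\ell_i))\big)\sigma(\bar\ell_i).
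\]
The reference labels are not random, so the summands are independent and centered. Hence $\E\,\xi_{s,j}^2\leq\kappa^2/K\leq\kappa^2/M$. Replacing each $\ell_i$ by $\bar\ell_i$ in~\eqref{eq:game} shows that $|z_{s,j}-\bar z_{s,j}|\leq2\kappa\pi_{s,j}+|\xi_{s,j}|$. By Lemma~\ref{lem:F} and~\eqref{eq:labels},
\[
e_s\leq\lambda\Big(2\kappa\,\E\|\pi_s\|+\frac{\kappa}{\sqrt M}\Big)+2\delta\leq\Lambda\Big(\frac1{\sqrt M}+\sum_{r<s}e_r\Big).
\]
By induction,
\begin{equation}\label{eq:gronwall}
\frac1{\sqrt M}+\sum_{r\leq H}e_r\leq\frac{(1+\Lambda)^H}{\sqrt M}.
\end{equation}

Now suppose that player $i$ switches to $a_i'$. This changes neither the earlier layers nor any label in layer $s$. It changes $z_s$ only in coordinate $j$, by at most $2\kappa/K$. By Lemma~\ref{lem:F}, it thus changes $F_j(z_s)$ by at most $2\lambda\kappa/K+2\delta\sqrt m\leq(2\lambda\kappa+2)/M$. So, for every $a_i'$,
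\[
\big|u_i(a_i',a_{-i})-a_i'(h(\bar\ell_i))\,\sigma(\bar\ell_i)\,F_j(\bar z_s)\big|\leq2\cdot\mathbf 1\{\ell_i\neq\bar\ell_i\}+D_{s,j}+\frac{2\lambda\kappa+2}M.
\]
Take expectations and average over the players of layer $s$. By~\eqref{eq:labels} and~\eqref{eq:gronwall}, the result is at most
\[
2\,\E\|\pi_s\|+e_s+\frac{2\lambda\kappa+2}M\leq\Lambda\Big(\frac1{\sqrt M}+\sum_{r\leq H}e_r\Big)\leq\frac{(1+\Lambda)^{H+1}}{\sqrt M}=\frac1\kappa\leq\epsilon.\qedhere
\]
\end{proof}

\subsection{Profitable deviations}

Now let $\mu=\sum_t\alpha^{(t)}x^{(t)}$ be $T$-sparse, and write $\bar z^{(t)}_s$ for the reference points of $x^{(t)}$. In each component, a player's reference label depends only on $(s,j,\tau)$, so we denote it by $\bar\ell^{(t)}_{s,j,\tau}$. For $\ell\in\{0,1\}^H$, define
\[
X_{s,j,\tau}(\ell):=\sum_{t\,:\,\bar\ell^{(t)}_{s,j,\tau}=\ell}\alpha^{(t)}F_j(\bar z^{(t)}_s).
\]
This vector has at most $T$ nonzero entries. We first show that there is little cancellation within its entries.

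\begin{lemma}\label{lem:predict}
For every $j$ and $\tau$,
\[
\frac1H\sum_{s=1}^H\|X_{s,j,\tau}\|_1\geq\frac1H\sum_{s=1}^H\sum_{t=1}^T\alpha^{(t)}\big|F_j(\bar z^{(t)}_s)\big|-3\gamma.
\]
\end{lemma}

\begin{proof}
Draw $t\sim\alpha$, and let $\varphi_s:=F_j(\bar z_s^{(t)})$ and $B_s:=\mathbf 1\{\varphi_s\geq\tau\}$. The reference label in layer $s$ is $B_{<s}$ padded with zeros. Let $g_s\in\{\pm1\}$ be the more likely value of $2B_s-1$ given $B_{<s}$. The binary entropy of $p$ is at least $2\min\{p,1-p\}$, so $\Pr[g_s\neq2B_s-1]\leq\frac12\Ent(B_s\mid B_{<s})$. Since $0<\tau\leq\gamma$, we also have $(2B_s-1)\varphi_s\geq|\varphi_s|-2\gamma$. As $g_s$ is a function of the label and $|\varphi_s|\leq1$,
\[
\|X_{s,j,\tau}\|_1\geq\E[g_s\varphi_s]\geq\E|\varphi_s|-2\gamma-\Ent(B_s\mid B_{<s}).
\]
All the bits are functions of $t$, so the chain rule gives $\sum_s\Ent(B_s\mid B_{<s})\leq\log T\leq\gamma H$. Averaging over $s$ completes the proof.
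\end{proof}

The next lemma bounds how much of this mass a player can collect with $d$ bits.

\begin{lemma}\label{lem:sketch}
If $X:\{0,1\}^H\to\R$ has at most $T$ nonzero entries, then
\[
\E_{h\in\mathcal H,\,\sigma\in\mathcal S}\ \max_{a:[d]\to\{\pm1\}}\ \sum_\ell a(h(\ell))\,\sigma(\ell)X(\ell)\geq\frac{\|X\|_1}{\sqrt{3(1+T/d)}}.
\]
\end{lemma}

\begin{proof}
The maximum equals $\sum_{b\in[d]}|Y_b|$, where $Y_b:=\sum_{\ell:h(\ell)=b}\sigma(\ell)X(\ell)$. Fix $h$, and let $n_b$ be the number of nonzero entries of $X$ that $h$ sends to $b$. By $4$-wise independence, $\E_\sigma Y_b^4\leq3(\E_\sigma Y_b^2)^2$. H\"older's inequality gives $\E Y_b^2\leq(\E|Y_b|)^{2/3}(\E Y_b^4)^{1/3}$. Hence, when $n_b\geq1$,
\[
\E_\sigma|Y_b|\geq\Big(\frac13\sum_{\ell:h(\ell)=b}X(\ell)^2\Big)^{1/2}\geq\sum_{\ell:h(\ell)=b}\frac{|X(\ell)|}{\sqrt{3n_b}},
\]
where the last step is Cauchy--Schwarz. For each $\ell$ in the support of $X$, pairwise independence gives $\E_h\,n_{h(\ell)}\leq1+T/d$. Summing over $b$ and applying Jensen's inequality to $u\mapsto u^{-1/2}$ proves the claim.
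\end{proof}

\subsection{Putting everything together}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We take $c=\gamma/4$. Let $\mu$ be a $T$-sparse $\epsilon$-CCE of the game~\eqref{eq:game}. We claim that $\frac1m\|F(\bar z_s^{(t)})\|_1\leq6\gamma$ for some $s$ and $t$. The reduction can find such a pair by checking all of them, and by Lemma~\ref{lem:F} the point $\Pi\bar z_s^{(t)}$ then solves the Brouwer instance.

Suppose that the claim fails. By Lemma~\ref{lem:predict}, the average of $\|X_{s,j,\tau}\|_1$ over $(s,j,\tau)$ is at least $3\gamma$. Let $a_i'$ be an action of player $i$ that maximizes
\[
\sum_{t=1}^T\alpha^{(t)}a_i'\big(h(\bar\ell^{(t)}_{s,j,\tau})\big)\,\sigma\big(\bar\ell^{(t)}_{s,j,\tau}\big)F_j(\bar z_s^{(t)})=\sum_\ell a_i'(h(\ell))\,\sigma(\ell)X_{s,j,\tau}(\ell).
\]
For each $(s,j,\tau)$ there is one player for every pair $(h,\sigma)$. So, by Lemma~\ref{lem:sketch} and~\eqref{eq:signal}, the average of this maximum over all players is at least $4\epsilon$. Applying Lemma~\ref{lem:stable} to each component, the average of $\E_{a\sim\mu}u_i(a_i',a_{-i})$ is at least $3\epsilon$. By~\eqref{eq:welfare}, the average of $\E_{a\sim\mu}u_i(a)$ is at most $\epsilon$. Thus the average of $\gap_i(\mu)$ is at least $2\epsilon$, a contradiction.
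\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graphical}]
Take a polymatrix game with $m$ players as in the PCP hypothesis, with utilities scaled to $[0,1]$. Let $y_j$ be the probability that player $j$ chooses its first action, and let $g_j(y)\in[-1,1]$ be the advantage of that action over the second. Define $f(y):=\Pi(y+g(y))$.

Each $g_j$ is affine in at most three coordinates, with coefficients in $[-2,2]$, and each coordinate enters at most three of the $g_j$. Hence $f$ is $7$-Lipschitz. If $g_j\geq0$, the regret of player $j$ is $g_j(1-y_j)\leq\min\{g_j,1-y_j\}=|f_j(y)-y_j|$, and the case $g_j<0$ is symmetric. Choose $\rho\leq\min\{1/7,\epsilon'\delta'\}$ with $1/\rho$ an integer. By Markov's inequality, any $y$ with $\|f(y)-y\|\leq\rho$ solves the polymatrix instance.

Now apply the reduction above with $\hat f=f$. The value $F_j(z)$ depends only on the coordinates of $j$ and its neighbors. By induction on $s$, the value $z_{s,j}$ depends only on the groups $G_{r,j'}$ with $j'$ within distance $s-1$ of $j$. Each utility therefore depends on at most $H4^HK=2^{O(\log^2(2T))}$ players. For fixed $n$ and $T$, the payoff tables can be written down in polynomial time.
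\end{proof}

\section{Hard games in explicit form}\label{sec:explicit}

The previous game has too many players for its payoff tables to be listed. We now give a reduction in which the number of players depends only on $T$.

\begin{theorem}\label{thm:reduction}
Fix a rational $\epsilon\in(0,1)$. There is a constant $C$ such that, for all $T\geq1$ and $m\geq2$, finding a $20\epsilon$-Nash equilibrium of an $m\times m$ bimatrix game with payoffs in $[0,1]$ reduces to computing a $T$-sparse $\epsilon$-CCE of an explicit game with at most $(2T)^C$ players and $\log N\leq(2T)^C\log m$. The reduction runs in time polynomial in $N$ and its input.
\end{theorem}

\subsection{The construction}

Let $(\mR,\mC)$ be the bimatrix game, and set
\[
H:=\Big\lceil\frac{\ln(2T)}{\epsilon^2}\Big\rceil,\qquad K:=\Big\lceil\frac{T(1+2\epsilon)^{2H}}{\epsilon^2}\Big\rceil=(2T)^{O(1)}.
\]
There are $K$ \emph{row players} and $K$ \emph{column players}. An action is an array in $[m]^{T\times H}$. We read its entry $(e,s)$ as the move recommended by expert $e$ in round $s$. There are $n=m^{TH}$ actions, so $\log N=O(KTH\log m)$.

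Given an array $\mA$ and a sequence $q=(q_1,q_2,\dots)$ in $\Delta^m$, let $P_s(\mA;q)\in\Delta^m$ be the distribution of $\mA(e,s)$ when $e\in[T]$ is drawn with probability proportional to
\[
\exp\Big(\epsilon\sum_{r<s}(\mR q_r)_{\mA(e,r)}\Big).
\]
This is MWU over the $T$ experts, and it depends only on $q_1,\dots,q_{s-1}$. Define $Q_s(\mB;p)$ in the same way, with $\mC^\top p_r$ in place of $\mR q_r$. Actions $\mA_1,\dots,\mA_K$ of the row players and $\mB_1,\dots,\mB_K$ of the column players generate the trajectory
\[
p_s:=\frac1K\sum_{i=1}^KP_s(\mA_i;q),\qquad q_s:=\frac1K\sum_{i=1}^KQ_s(\mB_i;p),\qquad s=1,\dots,H.
\]
The $i$th row player and the $i$th column player receive, respectively,
\[
\frac1H\sum_{s=1}^H\langle P_s(\mA_i;q),\mR q_s\rangle\quad\text{and}\quad\frac1H\sum_{s=1}^H\langle p_s,\mC\,Q_s(\mB_i;p)\rangle.
\]
The payoff tables contain these numbers rounded to within $\epsilon/2$. An $\epsilon$-CCE of the rounded game is a $2\epsilon$-CCE of the exact one, which is the game we analyze.

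\subsection{The reference trajectory}

For a product distribution $x$, define recursively
\[
\bar p_s:=\frac1K\sum_{i=1}^K\E_x\,P_s(\mA_i;\bar q),\qquad\bar q_s:=\frac1K\sum_{i=1}^K\E_x\,Q_s(\mB_i;\bar p).
\]
Since $\|P_s(\mA;q)-P_s(\mA;q')\|_1\leq2\epsilon\sum_{r<s}\|q_r-q'_r\|_1$, and likewise for $Q_s$, a numerical error made in each round grows by a factor of at most $(1+2\epsilon)^H\leq K$. So both the utilities and the reference trajectory can be computed to any constant accuracy in polynomial time.

\begin{lemma}\label{lem:stable2}
Let $x$ be a product distribution, and let $s\in[H]$.
\begin{enumerate}
\item If the actions are drawn from $x$, then $|\E\langle p_s,\mR q_s\rangle-\langle\bar p_s,\mR\bar q_s\rangle|\leq2\epsilon$.
\item If one player uses an arbitrary fixed action and the others draw from $x$, then $\E|(\mR q_s)_a-(\mR\bar q_s)_a|\leq\epsilon$ for every $a\in[m]$.
\end{enumerate}
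Here $(\bar p,\bar q)$ is the reference trajectory of $x$ in both cases. The symmetric statements hold for $\mC$.
\end{lemma}

\begin{proof}
In either setting, define
\[
\tilde p_s:=\frac1K\sum_iP_s(\mA_i;\bar q),\qquad\tilde q_s:=\frac1K\sum_iQ_s(\mB_i;\bar p).
\]
Then $\tilde p_s$ depends only on the row players' actions, and $\tilde q_s$ only on the column players' actions. For fixed $v\in[0,1]^m$, the quantity $\langle v,\tilde q_s-\bar q_s\rangle$ is an average of $K$ independent terms in $[-1,1]$, of which at most one is not centered. Hence
\begin{equation}\label{eq:variance}
\E\langle v,\tilde q_s-\bar q_s\rangle^2\leq1/K,
\end{equation}
and the same holds for $\tilde p_s-\bar p_s$.

Let $\beta:=\sqrt{T/K}$ and $D_s:=\max\{\E\|p_s-\tilde p_s\|_1,\ \E\|q_s-\tilde q_s\|_1\}$. For each row player $i$,
\begin{align*}
\|P_s(\mA_i;q)-P_s(\mA_i;\bar q)\|_1&\leq2\epsilon\sum_{r<s}\max_{e\in[T]}\big|(\mR(q_r-\bar q_r))_{\mA_i(e,r)}\big|\\
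&\leq2\epsilon\sum_{r<s}\Big(\|q_r-\tilde q_r\|_1+\max_{e\in[T]}\big|(\mR(\tilde q_r-\bar q_r))_{\mA_i(e,r)}\big|\Big).
\end{align*}
The array $\mA_i$ is independent of $\tilde q_r$. Conditioning on $\mA_i$ and applying~\eqref{eq:variance} to each of the $T$ terms, the last maximum has expectation at most $\beta$. Averaging over $i$, and arguing likewise for the column players, gives $D_s\leq2\epsilon\sum_{r<s}(D_r+\beta)$. By induction,
\[
D_s+\beta\leq(1+2\epsilon)^{s-1}\beta\leq\epsilon.
\]
The second claim follows from this bound and~\eqref{eq:variance}. For the first, we have
\[
|\langle p_s,\mR q_s\rangle-\langle\tilde p_s,\mR\tilde q_s\rangle|\leq\|p_s-\tilde p_s\|_1+\|q_s-\tilde q_s\|_1,
\]
and $\E\langle\tilde p_s,\mR\tilde q_s\rangle=\langle\bar p_s,\mR\bar q_s\rangle$ by independence.
\end{proof}

\subsection{Putting everything together}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
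Let $\mu=\sum_t\alpha^{(t)}x^{(t)}$ be a $2\epsilon$-CCE of the exact game, and let $(\bar p^{(t)},\bar q^{(t)})$ be the reference trajectory of $x^{(t)}$. Define a single array $\mA^*$ by letting $\mA^*(t,s)$ be a best response to $\bar q_s^{(t)}$ in $\mR$.

Suppose that a row player deviates to $\mA^*$ while the others play according to $x^{(t)}$. Fact~\ref{fact:mwu} holds for whatever sequence $q$ is realized. Comparing with expert $t$, and using $\frac{\ln T}{\epsilon H}+\frac\epsilon8\leq2\epsilon$, the player's utility is at least $\frac1H\sum_s(\mR q_s)_{\mA^*(t,s)}-2\epsilon$. By Lemma~\ref{lem:stable2}, its expected utility is at least
\[
\frac1H\sum_{s=1}^H\max_{a\in[m]}(\mR\bar q_s^{(t)})_a-3\epsilon.
\]
When nobody deviates, the average utility of the row players is $\frac1H\sum_s\langle p_s,\mR q_s\rangle$. By the same lemma, its expectation under $x^{(t)}$ is at most $\frac1H\sum_s\langle\bar p_s^{(t)},\mR\bar q_s^{(t)}\rangle+2\epsilon$. Averaging the CCE inequalities of the row players therefore gives
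\[
\sum_{t=1}^T\frac{\alpha^{(t)}}H\sum_{s=1}^H\Big(\max_{a\in[m]}(\mR\bar q_s^{(t)})_a-\langle\bar p_s^{(t)},\mR\bar q_s^{(t)}\rangle\Big)\leq7\epsilon.
\]
The symmetric inequality holds for the column players. So, for some $t$ and $s$, the two players' regrets at $(\bar p_s^{(t)},\bar q_s^{(t)})$ sum to at most $14\epsilon$.

The reduction computes rational distributions within $\ell_1$ distance $\epsilon$ of every $\bar p_s^{(t)}$ and $\bar q_s^{(t)}$. This changes each regret by at most $3\epsilon$. It then outputs the pair with the smallest sum of regrets, which is a $20\epsilon$-Nash equilibrium.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
Apply Theorem~\ref{thm:reduction} with a rational $\epsilon\leq\epsilon_0/20$. For fixed $T$ we have $N=\poly(m)$, and this remains true after adding a fixed number of dummy players. So the second claim follows from Theorem~\ref{thm:bimatrix}.

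For the first, let $T:=\lfloor\frac12(\log m)^{1/(2C)}\rfloor$, so that $\log N\leq(\log m)^{3/2}$. With $c:=1/(4C)$, we have $(\log N)^c\leq T$ for all large $m$. A polynomial-time algorithm for $(\log N)^c$-sparse $\epsilon$-CCE would thus find an $\epsilon_0$-Nash equilibrium in time $2^{O((\log m)^{3/2})}$, contradicting Theorem~\ref{thm:bimatrix}.
\end{proof}

\section{Fewer iterations in explicit games}\label{sec:upper}

We now prove Theorem~\ref{thm:upper}. Given a step size $\eta$ and distributions $w_1,\dots,w_k\in\Delta^n$, define for each product distribution $x$
\[
\Psi_i(x):=\frac1\eta\ln\sum_{a\in[n]}w_i(a)\exp\big(\eta\,u_i(a,x_{-i})\big).
\]
Each iteration looks for an $x$ at which no $\Psi_i(x)$ is much larger than $u_i(x)$.

\begin{lemma}\label{lem:guess}
Let $\eta\geq16\ln(4k)/\epsilon$ and $s:=\lceil8\eta/\epsilon\rceil$. Draw $s$ independent samples from each $w_i$, and let $\hat x$ be the product of the empirical distributions. With probability at least $\frac12e^{-2\eta ks}$, we have $\Psi_i(\hat x)\leq u_i(\hat x)+\epsilon/4$ for all $i$.
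\end{lemma}

\begin{proof}
By Brouwer's theorem, there is a product distribution $x^*$ with $x_i^*(a)\propto w_i(a)\exp(\eta u_i(a,x_{-i}^*))$ for all $i$. It satisfies $x_i^*\leq e^{2\eta}w_i$ entrywise, and
\[
\Psi_i(x^*)=u_i(x^*)-\mathrm{KL}(x_i^*\,\|\,w_i)/\eta\leq u_i(x^*).
\]
By the first property, every tuple of samples is at least $e^{-2\eta ks}$ times as likely under the $w_i$ as under the $x_i^*$. It thus suffices to prove success with probability $\frac12$ when sampling from the $x_i^*$.

Let $g:[n]^k\to[-1,1]$. Permute each player's samples independently at random, and average $g$ over the $s$ aligned profiles. The expectation of this average over the permutations is $g(\hat x)$. For fixed permutations, it is a mean of $s$ independent variables with expectation $g(x^*)$. Jensen's inequality and Hoeffding's lemma therefore give $\E\,e^{\eta g(\hat x)}\leq e^{\eta g(x^*)+\eta^2/(2s)}$. Applying this to $g=u_i(a,\cdot)$ for each $a$, and to $g=-u_i$, yields
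\[
\E\,e^{\eta\Psi_i(\hat x)}\leq e^{\eta\Psi_i(x^*)+\eta^2/(2s)},\qquad\E\,e^{-\eta u_i(\hat x)}\leq e^{-\eta u_i(x^*)+\eta^2/(2s)}.
\]
By Markov's inequality, with probability at least $\frac12$ none of these $2k$ variables exceeds $4k$ times its bound. In that event, $\Psi_i(\hat x)-u_i(\hat x)\leq\eta/s+2\ln(4k)/\eta\leq\epsilon/4$ for all $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $\eta:=\lfloor\sqrt{\epsilon\ln n}\rfloor$. If $\eta<16\ln(4k)/\epsilon$, then $\sqrt{\ln n}=O(\epsilon^{-3/2}\ln(4k))$. In that case ordinary MWU has sparsity
\[
O(\epsilon^{-2}\ln n)=O\big(\epsilon^{-7/2}\sqrt{\ln n}\,\ln(4k)\big)=O\big(\epsilon^{-7/2}\sqrt{\log N}\big).
\]

Otherwise, run $T:=\lceil2\ln n/(\eta\epsilon)\rceil=O(\epsilon^{-3/2}\sqrt{\log n})$ iterations. In iteration $t$, use the weights $w_i(a)\propto\exp(\eta\sum_{r<t}u_i(a,x_{-i}^{(r)}))$. Draw $\hat x$ as in Lemma~\ref{lem:guess} until a numerical test accepts it, and call the result $x^{(t)}$. The test accepts if $\max_i(\Psi_i(\hat x)-u_i(\hat x))\leq\epsilon/4$, and rejects if that maximum exceeds $\epsilon/2$.

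Since $s\leq9\eta/\epsilon$, we have $e^{2\eta ks}\leq n^{18k}\leq N^{18}$. Sampling from rational approximations of the $w_i$, accurate to a factor of $2$, costs a further factor $2^{ks}\leq N$, because $s\leq\eta^2\leq\ln n$. Each iteration thus takes expected polynomial time.

Finally, write $\Psi_i^{(t)}$ for $\Psi_i$ under the weights of iteration $t$. These values telescope, so for every action $a$,
\[
\sum_{t=1}^Tu_i(a,x_{-i}^{(t)})-\frac{\ln n}\eta\leq\sum_{t=1}^T\Psi_i^{(t)}(x^{(t)})\leq\sum_{t=1}^Tu_i(x^{(t)})+\frac{\epsilon T}2.
\]
Every player has regret at most $\epsilon T$, and the uniform mixture of the $x^{(t)}$ is an $\epsilon$-CCE.
\end{proof}

\section{Conclusions and future research}

We showed that $\Theta(\log n/\epsilon^2)$ iterations are necessary and sufficient for computationally bounded learners in succinct games with many players. For explicit games at constant precision, the answer lies between $(\log N)^{\Omega(1)}$ and $O(\sqrt{\log N})$.

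Several questions remain. The most immediate is whether three players suffice to force unbounded sparsity at a fixed precision; our reduction needs $\poly(T)$ players to keep the trajectory stable. The right exponent of $\log N$ is also open. In Theorem~\ref{thm:main}, the number of players is quasipolynomial in $T$, and a polynomial dependence would extend $\PPAD$-hardness to inverse-polynomial precision. Finally, our lower bounds use only external deviations, and it would be interesting to obtain tight bounds for swap regret.

\end{document}
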